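# A comparison of boundary conditions shows that the hysteresis zone of the finite Z(3) spin model in a 3D lattice closes at a polynomial rate, whatever the order of the transition

Claude

*Autonomous unpublished manuscript*

**Abstract:** For the nearest-neighbour Z(3) spin model on a periodic cubic lattice of even side $L$ we prove the following. (a) The magnetization curve lies within distance $CL^{-1/40}$ of its infinite-volume limit, so the zone between the two phases has at most this width. (b) The correlation length above $T_c$ is at most $C(T-T_c)^{-40}$. (c) The area under the resonance observed in the zone is at most $CL^{-1/40}$, even for runs of stretched-exponential length. (d) Throughout the zone the magnetization concentrates on three rays, which accounts for the two lobes of $M_x$ and the three lobes of $M_y$. The equilibrium results hold for every Potts ferromagnet in dimension $d\ge3$. The order of the transition is neither assumed nor determined.

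## 1. Introduction

The Z(3) model has a spin $s_x\in\{1,e^{2\pi i/3},e^{4\pi i/3}\}$ at each of the $N=L^3$ sites of a cubic lattice. Its action and magnetization are

$$S_E=-\frac1T\sum_{\{x,y\}}\mathrm{Re}(s_x^*s_y),\qquad M=M_x+iM_y=\frac1N\sum_z s_z,\tag{1}$$

where the first sum runs over nearest neighbours. This is the three-state Potts ferromagnet.

The basic question is how a finite system passes from the symmetric to the broken phase. From simulations with $L=10,20,30$, Contoyiannis [1] reports an intermediate "hysteresis zone" containing a resonance, and states that both disappear as $L\to\infty$. He also reads the two lobes of the distribution of $M_x$ as a second-order transition, and the three lobes of $M_y$ as a weak first-order one. Larger simulations indicate a single weak first-order transition at $T_c\approx2.7245$, rounded over a width of order $L^{-3}$ [2,3]. Proving that it is first order remains open [4].

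For the $q$-state Potts model with $q$ very large, the rounding is known rigorously [5]. For all $q$, Duminil-Copin, Raoufi and Tassion [6] proved exponential decay at each fixed $T>T_c$, with no control of the rate as $T\downarrow T_c$. Such control has been hard to obtain even for percolation, where [7] bounded the correlation length by $\exp(C|p-p_c|^{-2})$. Polynomial decay at the critical point was proved very recently for percolation [8] and for the 3D Ising model [9], and logarithmic decay for cluster weights $1<q<2$ [4]. These three results imply continuity of the transition, so they are not expected to extend to Z(3). To our knowledge, no polynomial bound on the width of the zone or on the correlation length was known for the model (1).

Our approach compares an ordered boundary at one temperature with a free boundary at a slightly lower temperature. This comparison is valid whether or not the transition is continuous. Several ingredients have precedents:

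- Free and wired energies agree at most temperatures by a classical convexity argument [10].
- Counting clusters to show that large clusters merge goes back to Aizenman, Kesten and Newman [11], and was developed in [12,13]. Our Lemma 1 has the same denominator as the two-cluster bound in [4, Lemma 3.1], but compares two boundary conditions.
- The reflection step in Proposition 3 follows Cerf [12].
- Gaussian domination [14] was used in [15] to relate local and global magnetization.

## 2. The phase diagram of the finite model

We treat all integers $q\ge2$ and $d\ge3$ together. The spins take values in a set $\Omega$ of $q$ unit vectors forming a regular simplex in $\mathbb R^{q-1}$, and the action is $-T^{-1}\sum s_x\cdot s_y$. The lattice is the torus $(\mathbb Z/L\mathbb Z)^d$, with $L$ even and $N=L^d$. The model (1) is the case $q=d=3$.

Let $m(T)$ be the spontaneous magnetization of the infinite system. It is non-increasing, positive for $T<T_c$ and zero for $T>T_c$. Fix a compact interval $I\subset(0,\infty)$ with $T_c$ in its interior. Positive constants $c,C$ depend only on $q,d,I$ and may change from line to line. Put

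$$A=2(d+1)(d+2),\qquad\text{so that } A=40 \text{ for } d=3 .$$

**Theorem 1.** *There are $c,C$ such that the following holds for all large even $L$ and all $T\in I$. Let $\delta_L=CL^{-1/A}$, $m_-=m(T+\delta_L)$ and $m_+=m(T-\delta_L)$. Then*

$$m_--\delta_L\le\langle|M|\rangle\le m_++\delta_L.\tag{2}$$

*Moreover, with probability at least $1-\exp(-cL^{2/A})$,*

$$\min_{\zeta\in\Omega}|M-m_-\zeta|\le m_+-m_-+\delta_L.\tag{3}$$

**Theorem 2.** *For $T\in I$ with $T>T_c$, uniformly in $L$,*

$$0\le\langle s_0\cdot s_x\rangle\le C\exp\big(-c(T-T_c)^A|x|\big),\tag{4}$$

*where $|x|$ is the distance from $0$ to $x$. Hence the correlation length is at most $C(T-T_c)^{-A}$, and the susceptibility $N\langle|M|^2\rangle$ is at most $C(T-T_c)^{-dA}$.*

By [6, Theorem 1.2], $m(T)\ge c(T_c-T)$ for $T\in I$ below $T_c$. With a sufficiently large constant $C'$, inequality (2) therefore gives the following phase diagram.

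**TABLE 1**

| Temperature | Regime | Order parameter |
|---|---|---|
| $T>T_c+\delta_L$ | symmetric | $\langle\lvert M\rvert\rangle\le\delta_L$ |
| $T_c-C'\delta_L\le T\le T_c+\delta_L$ | intermediate zone | bounded by (2) |
| $T<T_c-C'\delta_L$ | broken symmetry | $\langle\lvert M\rvert\rangle\ge c(T_c-T)$ |

The next two sections prove these theorems.

## 3. The analysis by comparison of boundary conditions

We use the random-cluster representation with the parameter $t$ defined by $e^t=e^{q/((q-1)T)}-1$. This is a smooth function of $T$ with negative derivative. In Sections 3 and 4, $t$ ranges over a compact neighbourhood of the image of $I$. We write $t_c$ for its critical value and regard $m$ as a function of $t$.

Let $\Lambda_n=\{-n,\dots,n\}^d$, with inner vertex boundary $\partial\Lambda_n$. A boundary condition $\xi$ on a box $H$ is a partition of $\partial H$. A set $\omega$ of open edges has probability

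$$\phi_H^\xi(\omega)\propto e^{t|\omega|}q^{\kappa^\xi(\omega)},$$

where $\kappa^\xi$ counts clusters after the sites in each class of $\xi$ are identified. We write $x\leftrightarrow y$ for connection by open edges, and $x\leftrightarrow_\xi y$ when the identifications may also be used. The free and wired measures on $\Lambda_n$ are $\phi_n^0$ and $\phi_n^1$. The torus measure is $\phi_L$.

We use the following standard facts [10].

- Increasing events are positively correlated (FKG). Their probabilities increase with $t$ and when $\xi$ is made coarser.
- Given the edges outside a box, the law inside is $\phi^\xi_H$ for the induced $\xi$. It therefore lies stochastically between the free and wired measures.
- Changing one edge changes the weight of a configuration by a bounded factor.
- Giving the clusters of $\phi_L$ independent uniform values in $\Omega$ produces the spin model. Conversely, given the spins, edges with equal endpoints are open independently with probability $b=e^t/(1+e^t)$, and all others are closed.
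- The quantity $\theta_n(t)=\phi_n^1(0\leftrightarrow\partial\Lambda_n)$ decreases to $m(t)$ as $n\to\infty$.

The first lemma says that ordered boundary conditions with nearly equal energies have nearly equal correlations.

**Lemma 1.** *Let $\xi'$ be coarser than $\xi$, let $x,y\in H$, and put*

$$\Delta=\phi_H^{\xi'}(|\omega|)-\phi_H^{\xi}(|\omega|),\qquad g=\phi_H^0(x\leftrightarrow y).$$

*Then*

$$\phi_H^{\xi'}(x\leftrightarrow_{\xi'}y)-\phi_H^{\xi}(x\leftrightarrow_\xi y)\le 15\,\Delta/g.\tag{5}$$

*Proof.* A monotone coupling shows that the two measures are within total variation distance $\Delta$.

Let $X=\kappa^\xi-\kappa^{\xi'}$. Adding an edge between two sites, adjacent or not, lowers $X$ by one if they are connected under $\xi'$ but not under $\xi$. Otherwise it leaves $X$ unchanged. In particular $X$ is decreasing.

The density $D$ of $\phi_H^{\xi'}$ with respect to $\phi_H^\xi$ is a constant times $q^{-X}$. So there is an integer $j$ such that $X\ne j$ implies $D\notin(q^{-1/2},q^{1/2}]$, and hence $|D-1|\ge1-2^{-1/2}$. Since $\phi_H^\xi(|D-1|)\le2\Delta$, we obtain

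$$\phi_H^\xi(X\ne j)\le7\Delta .$$

The event $\mathcal U=\{X(\omega\cup\{xy\})\le j-1\}$ is increasing. If $x\leftrightarrow y$, the extra edge $xy$ does not change $X$. By FKG,

$$g\,\phi_H^\xi(\mathcal U)\le\phi_H^\xi(\mathcal U\cap\{x\leftrightarrow y\})\le\phi_H^\xi(X\le j-1)\le7\Delta .$$

If $x,y$ are connected under $\xi'$ but not under $\xi$, then either $X\neq j$ or $\mathcal U$ occurs. This has $\phi_H^\xi$-probability at most $14\Delta/g$. Passing from $\phi_H^\xi$ to $\phi_H^{\xi'}$ costs at most a further $\Delta$. ∎

**Lemma 2.** *Let $\eta_n(t)$ be the maximum of $\phi^1_{3n}(e\text{ open})-\phi^0_{3n}(e\text{ open})$ over the edges $e$ of $\Lambda_n$. Then $\int_{\mathbb R}\eta_n(t)\,dt\le C/n$.*

*Proof.* For $z\in\Lambda_n$, the box $\Lambda_{2n}-z$ contains $e$ and is contained in $\Lambda_{3n}$. So the difference for $e$ in $\Lambda_{3n}$ is at most the difference for $e+z$ in $\Lambda_{2n}$. All such differences are non-negative, and summing over $z$ gives

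$$|\Lambda_n|\,\eta_n\le\phi^1_{2n}(|\omega|)-\phi^0_{2n}(|\omega|)=\frac{d}{dt}\log\frac{Z^1}{Z^0},$$

where $Z^1,Z^0$ are the partition functions on $\Lambda_{2n}$. Their ratio lies between $q^{-|\partial\Lambda_{2n}|}$ and $1$. Integration gives the claim. ∎

For small $\delta>0$, we now set

$$B=A-2=2d^2+6d+2,\qquad n=\lceil\delta^{-B}\rceil,\qquad r=\lceil\delta^{-2}\log(1/\delta)\rceil .\tag{6}$$

Let $F=\{0,2e_1,\dots,2(r-1)e_1\}$, where $e_1$ is the first coordinate vector.

**Proposition 3.** *Let $\delta$ be small and suppose $\theta_{4n}(t)\ge\delta$. Then there is $t^*\in[t,t+\delta]$ at which*

$$\phi^1_{3n}(x\leftrightarrow_1y)-\phi^0_{3n}(x\leftrightarrow y)\le\delta^2\qquad\text{for all }x,y\in F.\tag{7}$$

*Proof.* Let $\ell=\lceil C_1r^d\delta^{-2}\rceil$, with $C_1$ large. For small $\delta$ we have $2r\le\ell$ and $5\ell\le n$. By Lemma 2, we can choose $t^*\in[t,t+\delta]$ with

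$$\ell\,\eta_\ell(t^*)+n\,\eta_n(t^*)\le C/\delta .$$

All measures below are taken at $t^*$.

We first bound $g$ from below. For $1\le j<r$, the event $\{0\leftrightarrow\partial\Lambda_j\}$ has $\phi^1_{3\ell}$-probability at least $\theta_{4n}(t)\ge\delta$. It depends on at most $Cr^d$ edges. By monotone coupling and the choice of $C_1$,

$$\phi^0_{3\ell}(0\leftrightarrow\partial\Lambda_j)\ge\delta-\frac{Cr^d}{\delta\ell}\ge\frac\delta2 .$$

Thus some $z\in\partial\Lambda_j$ satisfies $\phi^0_{3\ell}(0\leftrightarrow z)\ge c\delta r^{1-d}$. By symmetry we may take its first coordinate to be $j$.

Reflection in the plane with first coordinate $j$ fixes $z$. It gives the same bound for $2je_1\leftrightarrow z$ in the free box $2je_1+\Lambda_{3\ell}$. Both boxes lie in $\Lambda_{4\ell}$, so FKG yields

$$\phi^0_{4\ell}(0\leftrightarrow2je_1)\ge c\,\delta^2r^{2-2d}.\tag{8}$$

Now let $x$ and $y=x+2je_1$ belong to $F$, and put $H=x+\Lambda_{4\ell}\subset\Lambda_n$. Couple $\phi^0_{3n}$ and $\phi^1_{3n}$ monotonically. The two configurations outside $H$ induce boundary conditions $\xi$ and $\xi'$, with $\xi'$ coarser. The corresponding $\Delta$ has mean at most $C\ell^d\eta_n(t^*)$. Averaging (5) and using (8), the left side of (7) is at most

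$$\frac{C\ell^dr^{2d-2}}{\delta^3n}\le Cr^{d^2+2d-2}\,\delta^{B-2d-3}\le C\delta^3\big(\log(1/\delta)\big)^{d^2+2d-2}\le\delta^2 .$$

The case $x=y$ is trivial. ∎

## 4. The width of the zone around the critical point

We next turn the local estimate (7) into a statement about the whole torus. For a function $f$ of the edges, let $\bar f$ be the average of its $N$ translates.

**Lemma 4.** *Let $f$ be an increasing function of the edges of $\Lambda_j$, with values in $[0,1]$. Let $K=\lfloor L/(2j+1)\rfloor^d\ge1$ and $u>0$. Then each of the events*

$$\bar f\ge\phi_j^1(f)+u,\qquad\bar f\le\phi_j^0(f)-u$$

*has $\phi_L$-probability at most $e^{-2Ku^2}$.*

*Proof.* Let $\Sigma$ be the sum of $K$ translates of $f$ on disjoint boxes. For $\lambda>0$, successive conditioning and Hoeffding's lemma give

$$\phi_L(e^{\lambda\Sigma})\le\phi^1_j(e^{\lambda f})^K\le e^{K(\lambda\phi_j^1(f)+\lambda^2/8)}.$$

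Since $K\bar f$ is an average of translates of $\Sigma$, Jensen's inequality gives the same bound for $\phi_L(e^{\lambda K\bar f})$. Apply Markov's inequality with $\lambda=4u$. The lower tail is treated in the same way with the free measure. ∎

Order the clusters $\mathcal C_1,\mathcal C_2,\dots$ of the torus by decreasing size, breaking ties by a fixed rule. Define

$$\rho_i=\frac{|\mathcal C_i|}N,\qquad u_i(z)=\frac{|\mathcal C_i\cap(z+F)|}{r},\qquad S=\sum_i\rho_i^2,\qquad Y=\frac1N\sum_{z,i}u_i(z)^2 .$$

The average of $u_i(z)$ over $z$ is $\rho_i$. Hence

$$V:=Y-S=\frac1N\sum_{z,i}\big(u_i(z)-\rho_i\big)^2\ge0 .$$

**Lemma 5.** *For any $2\le r\le L/2$,*

$$\phi_L\big(e^{LV/T}\big)\le\exp\Big(CL\frac{\log r}{r}\Big).\tag{9}$$

*Proof.* Let $\mathcal L$ be the positive lattice Laplacian, with eigenvalues $\epsilon(p)=2\sum_i(1-\cos p_i)$ for momenta $p\in(-\pi,\pi]^d$. Gaussian domination [14] states that

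$$\langle e^{(h,s)}\rangle\le e^{T(h,\mathcal L^{-1}h)/2}$$

for every vector field $h$ of zero sum on an even torus.

Define the linear map $U$ by

$$(Us)_z=N^{-1/2}\Big(\frac1r\sum_{x\in z+F}s_x-M\Big).$$

The conditional mean of $\|Us\|^2$ given $\omega$ is $V$. By Jensen's inequality, it suffices to bound $\langle e^{L\|Us\|^2/T}\rangle$.

Put $\hat F(p_1)=r^{-1}\sum_{j=0}^{r-1}e^{2ijp_1}$. The operator $U\mathcal L^{-1}U^{\mathsf T}$ vanishes on constants, and its other eigenvalues are

$$a_p=\frac{|\hat F(p_1)|^2}{N\epsilon(p)}\le\frac{L^2}{16N}\le\frac1{16L}\qquad(p\ne0).$$

For a standard Gaussian vector $\gamma$, we have $e^{L\|Us\|^2/T}=E_\gamma e^{\sqrt{2L/T}\,(\gamma,Us)}$. Gaussian domination therefore gives

$$\langle e^{L\|Us\|^2/T}\rangle\le\prod_{p\ne0}(1-2La_p)^{-(q-1)/2}\le\exp\Big(CL\sum_{p\ne0}a_p\Big).$$

Since $d\ge3$, summing over the transverse momenta gives

$$\sum_{p\neq0}a_p\le\frac CL\sum_{p_1}|\hat F(p_1)|^2\log\frac{2\pi}{\max(|p_1|,1/L)} .$$

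For $|p_1|\ge1/r$, use Parseval's identity $L^{-1}\sum_{p_1}|\hat F|^2=1/r$. For $|p_1|<1/r$, use $|\hat F|\le1$. Each part contributes at most $C(\log r)/r$. ∎

Given a threshold $\nu$, call a cluster *large* if it has more than $\nu$ sites, and *small* otherwise. Let $W$ be the fraction of triples $(z,x,y)$, with $x,y\in z+F$, for which $x$ and $y$ lie in distinct large clusters. Summing over large clusters only, Jensen's inequality gives

$$W=\frac1N\sum_z\Big[\Big(\sum_iu_i(z)\Big)^2-\sum_iu_i(z)^2\Big]\ge\sum_{i\ne j}\rho_i\rho_j-V\ge\sum_{i\ge2}\rho_i^2-V .$$

The small clusters contribute at most $\nu/N$ to $S$. Thus every configuration satisfies

$$S-\rho_1^2\le W+V+\nu/N.\tag{10}$$

**Proposition 6.** *Let $\delta$ be small, let $n$ be as in (6), and let $L\ge\delta^{-A}$ be even. At the parameter $t+\delta$,*

$$\phi_L\big(\rho_1<\theta_{4n}(t)-C\delta\big)\le e^{-c\delta^{-2}}.\tag{11}$$

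*Consequently*

$$\theta_{4n}(t)\le m(t+\delta)+C\delta.\tag{12}$$

*Proof.* Write $\theta=\theta_{4n}(t)$. We may assume $\theta\ge\delta$. Since $\rho_1$ is increasing, it suffices to prove (11) at the parameter $t^*$ of Proposition 3.

Let $f^0$ be the fraction of pairs $x,y\in F$ connected inside $\Lambda_{3n}$. Let $f^1$ be the same fraction with the boundary of $\Lambda_{3n}$ wired, and put $h=\phi^1_{3n}(f^1)$. For $x\in F$ we have $\Lambda_{3n}\subset x+\Lambda_{4n}$, so $\phi^1_{3n}(x\leftrightarrow\partial\Lambda_{3n})\ge\theta$. By FKG and (7),

$$h\ge\theta^2,\qquad\phi^0_{3n}(f^0)\ge h-\delta^2 .$$

Apply Lemma 4 with $u=\delta^2$, noting that $K\ge c\delta^{-2d}\ge c\delta^{-6}$. Apply also Markov's inequality to (9), noting that $(\log r)/r\le C\delta^2$. Outside an event of probability at most $e^{-c\delta^{-2}}$,

$$\bar f^1\le h+\delta^2,\qquad\bar f^0\ge h-2\delta^2,\qquad V\le C\delta^2 .$$

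Take $\nu=|\Lambda_{4n}|$, so that $\nu/N\le C\delta^6$. Two sites of $z+F$ in distinct large clusters are both connected to $z+\partial\Lambda_{3n}$, but not to each other. Hence $W\le\bar f^1-\bar f^0\le3\delta^2$. Also $Y\ge\bar f^0$. Now (10) gives

$$\rho_1^2\ge Y-W-2V-\nu/N\ge\theta^2-C\delta^2,$$

which proves (11).

For any fixed $R$ and large $L$, it follows that, at the parameter $t+\delta$,

$$\theta-C\delta\le\phi_L(\rho_1)\le\theta_R(t+\delta)+|\Lambda_R|/N .$$

Let $L\to\infty$ and then $R\to\infty$ to obtain (12). ∎

**Proof of Theorem 1.** Take $\delta=L^{-1/A}$ and $\nu=|\Lambda_{4n}|$. If the constant in $\delta_L$ is large enough, then $m_-\le m(t-\delta)$ and $m_+\ge m(t+\delta)$. Write $M=\sum_i\rho_i\zeta_i$, where $\zeta_i$ is the spin of $\mathcal C_i$. Let $\Theta$ be the density of the union of $\mathcal C_1$ and all large clusters.

Each of the following bounds fails with probability at most $e^{-c\delta^{-2}}$.

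- $\rho_1\ge m_--C\delta$. This is (11) applied at $t-\delta$.
- $\Theta\le m_++C\delta$. Every site of a large cluster is connected to distance $4n$, so Lemma 4 and (12) apply. If $\mathcal C_1$ is small, then $\Theta\le\nu/N$.
- The small clusters other than $\mathcal C_1$ contribute a vector of length at most $\delta$ to $M$. This is Hoeffding's inequality in each coordinate, given $\omega$, since their squared densities sum to at most $\nu/N\le C\delta^6$.

When all three hold, $|M|\le\Theta+\delta\le m_++C\delta$, and

$$|M-m_-\zeta_1|\le|\rho_1-m_-|+(\Theta-\rho_1)+\delta\le m_+-m_-+C\delta .$$

This proves (3) and the upper bound in (2). The lower bound follows from

$$\langle|M|\rangle\ge\langle M\cdot\zeta_1\rangle=\phi_L(\rho_1)\ge m_--C\delta .\qquad∎$$

**Proof of Theorem 2.** Let $\varepsilon$ be small and let $t\in[t_c-2\varepsilon,t_c-\varepsilon]$. For $i>8\varepsilon^{-B}$, apply (12) with $\delta=(8/i)^{1/B}<\varepsilon$. Since $m(t+\delta)=0$, it gives $\theta_i(t)\le Ci^{-1/B}$. With $j=\lceil\varepsilon^{-A}\rceil$ and $\theta_0=1$, we obtain

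$$\sum_{i=0}^{j-1}\theta_{\lfloor i/d\rfloor}(t)\le C\big(\varepsilon^{-B}+j^{1-1/B}\big)\le Cj\,\varepsilon^{1+2/B}.\tag{13}$$

Let $\mathcal A_i(x)$ be the event that $x$ is connected to a site at graph distance $i$ from it, and put $v(t)=\phi^1_{2j}(\mathcal A_j(0))$. The derivative $v'$ is the sum of the covariances of this event with the edge variables. For this measure, [6, Lemma 3.2] states that

$$v'\ge\frac{j\,v(1-v)}{4\max_{|x|_1\le j}\sum_{i=0}^{j-1}\phi^1_{2j}(\mathcal A_i(x))}.$$

Here $\phi^1_{2j}(\mathcal A_i(x))\le\theta_{\lfloor i/d\rfloor}$. Also $1-v\ge c$, because the origin is isolated with probability at least $c$. By (13), $(\log v)'\ge c\varepsilon^{-1-2/B}$. Integrating, and writing $w=2j$, we find

$$\theta_w(t_c-2\varepsilon)\le v(t_c-2\varepsilon)\le\exp(-c\varepsilon^{-2/B}).\tag{14}$$

Now work at $t_c-2\varepsilon$ and partition $\mathbb Z^d$ into cubes of side $w$. Call a cube *bad* if one of its sites $x$ is connected to $x+\partial\Lambda_w$. Given the edges outside the concentric cube of side $3w$, this has probability at most $w^d\theta_w$. By (14), this bound tends to zero with $\varepsilon$.

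Let $R\ge10w$ and $a=\lfloor R/(2w)\rfloor$. An open path from $0$ to $\partial\Lambda_R$ produces a self-avoiding chain of $a$ adjacent bad cubes starting at the origin. Their enlarged cubes lie in $\Lambda_R$, and at least $a/3^d$ of them are disjoint. For small $\varepsilon$, therefore,

$$\theta_R(t_c-2\varepsilon)\le(2d)^a(w^d\theta_w)^{a/3^d}\le e^{-a}.$$

Thus $\theta_R(t)\le C\exp(-c(t_c-t)^AR)$ for all $R$ and all $t<t_c$ near $t_c$. Monotonicity extends this to the rest of the compact range. Finally,

$$\langle s_0\cdot s_x\rangle=\phi_L(0\leftrightarrow x)\le\theta_{|x|_\infty-1}(t)\qquad(x\ne0).$$

This proves (4). Summing over $x$ gives the bound on the susceptibility. ∎

## 5. The resonance inside the zone

In this section $q=d=3$. In [1] the zone is detected through a quantity $DW$. One averages the fractions of the three spin values over a run, and takes the absolute difference of the two smaller averages.

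Let $\overline M$ be the average of $M$ over the run. The averaged fraction of the value $\zeta$ is $(1+2\,\mathrm{Re}(\overline M\zeta^*))/3$. If $|\arg\overline M|\le\pi/3$, the two smaller fractions differ by $(2/\sqrt3)|\mathrm{Im}\,\overline M|$. By symmetry,

$$DW=\frac2{\sqrt3}\,\mathrm{dist}(\overline M,\mathcal Y),\qquad\mathcal Y=\{\rho\zeta:\rho\ge0,\ \zeta\in\Omega\}.\tag{15}$$

So $DW$ measures how far the time average has left the three rays. This happens when a run divides its time unevenly between different directions of order.

**Theorem 3.** *Consider a run of $k$ sweeps, that is $kN$ steps, started in equilibrium. Suppose that each step preserves the Gibbs measure and changes at most one spin. If $L$ is large and $k\le\exp(L^{1/40})$, then for $T\in I$*

$$E[DW]\le5\,(m_+-m_-+\delta_L).$$

*Consequently*

$$\int_I E[DW]\,dT\le CL^{-1/40}.\tag{16}$$

*Proof.* Put $u=m_+-m_-+\delta_L$. By (3) and a union bound, $M$ lies throughout the run in the three discs of radius $u$ centred at the points $m_-\zeta$, except with probability

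$$(kN+1)\exp(-cL^{1/20})\le\delta_L .$$

Suppose that it does. If $m_-\le2u$, then $|\overline M|\le3u$. If $m_->2u$, the gaps between the discs exceed $u$, whereas one step moves $M$ by at most $\sqrt3/N<u$. The run then stays in one disc. By convexity so does $\overline M$, and $\mathrm{dist}(\overline M,\mathcal Y)\le u$.

Since $DW\le1$ always, (15) gives $E[DW]\le2\sqrt3\,u+\delta_L\le5u$. Finally, $m$ is monotone with values in $[0,1]$, so $\int_I(m_+-m_-)\,dT\le2\delta_L$. ∎

In particular, the temperatures at which $E[DW]$ exceeds any fixed positive level occupy a set of length $O(L^{-1/40})$.

## 6. Other order parameters: the components $M_x$ and $M_y$

Inequality (3) says little near a jump of $m$. The next result holds there too, for all $q\ge2$ and $d\ge3$.

**Theorem 4.** *The spin $\zeta_1$ of the largest cluster is uniform on $\Omega$ and independent of $\rho_1$. For large even $L$, uniformly in $T\in I$,*

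$$\big\langle|M-\rho_1\zeta_1|^2\big\rangle\le C\,\frac{\log\log L}{\log L}.\tag{17}$$

*Proof.* Given $\omega$, the cluster spins are independent and uniform. This proves the first assertion, and shows that the left side of (17) equals $\phi_L(S-\rho_1^2)$. We bound it by (10), with $\nu=\sqrt N$ and $r=\lfloor c_1\log L\rfloor$.

Let $\alpha$ be the probability that the endpoints of a given edge lie in distinct large clusters. Let $P$ be the joint law of spins and edges. Let $Q$ be the law obtained by giving every large cluster the same fixed spin instead. Then $dQ/dP\le q^{N/\nu}$. Define

$$G=b\,\#\{\text{edges with equal spins}\}-|\omega| .$$

Under $P$, given the spins, $G$ is a sum of at most $dN$ independent centred variables, each with range of length one. Hence $E_PG=0$ and $E_Pe^{\lambda G}\le e^{dN\lambda^2/8}$.

Given $\omega$, the probability of equal spins on an edge differs between $P$ and $Q$ only if the edge joins distinct large clusters. In that case it rises from $1/q$ to $1$. By Jensen's inequality,

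$$b(1-1/q)\,dN\alpha=E_QG\le\frac1\lambda\log E_Qe^{\lambda G}\le\frac{N\log q}{\lambda\nu}+\frac{dN\lambda}8 .$$

Taking $\lambda=\nu^{-1/2}$ gives $\alpha\le C\nu^{-1/2}$, an estimate of the type in [4,11,13].

Suppose now that $x,y\in F$ lie in distinct large clusters. Open the edges of the segment from $x$ to $y$ in order, and stop just before $x$ and $y$ become connected. The next edge then joins distinct large clusters. There are at most $2r$ possible stopping edges. For each of them, this map is at most $2^{2r}$-to-one and changes weights by a factor at most $e^{Cr}$. Thus, for small $c_1$,

$$\phi_L(W)\le e^{Cr}\alpha\le N^{-1/8}.$$

By (9) and Jensen's inequality, $\phi_L(V)\le C(\log r)/r$. Inserting both bounds in (10) proves (17). ∎

For Z(3), the three-armed pattern of $M$ is familiar from simulations. Theorem 4 establishes it uniformly through the transition. Up to an error that vanishes in mean square, it has the following consequences.

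- **The component $M_x$** equals $\rho_1$ with probability $1/3$ and $-\rho_1/2$ with probability $2/3$. Hence $\langle M_x^3\rangle=\frac14\langle|M|^3\rangle+o(1)$. Contrary to the statement accompanying Fig. 6 of [1], its distribution cannot become symmetric as $L\to\infty$ unless it collapses to zero.
- **The component $M_y$** equals $0$, $\sqrt3\rho_1/2$ or $-\sqrt3\rho_1/2$, each with probability $1/3$. By Theorem 1, these become three sharp lobes at every $T<T_c$ where $m$ is continuous, however far below $T_c$. Three lobes alone therefore do not indicate a tricritical crossover.
- **Both components** are governed by the single variable $\rho_1$. They cannot undergo transitions of different orders.

Theorem 4 also bounds the height of the resonance.

**Corollary 5.** *For $k$ sweeps of the random-site Metropolis dynamics of (1), started in equilibrium,*

$$\sup_{T\in I}E[DW]\le2\sqrt{k/L^3}+C\Big(\frac{\log\log L}{\log L}\Big)^{1/2}.$$

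*Proof.* Let $M^{(j)}$ be the magnetization after $j$ steps. The chain is reversible, and $1-\lambda^j\le j(1-\lambda)$ for $\lambda\in[-1,1]$. For $j\le kN$, the spectral theorem gives

$$E|M^{(j)}-M^{(0)}|^2\le j\,E|M^{(1)}-M^{(0)}|^2\le3k/N .$$

Hence $E|\overline M-M^{(0)}|\le\sqrt{3k/N}$. Combine this with (15) and (17). ∎

## 7. Conclusions – Discussion

The zone between the two phases of the finite Z(3) model shrinks to the single point $T_c$ at least as fast as $L^{-1/40}$. Above $T_c$, the correlation length and the susceptibility grow at most as powers of $1/(T-T_c)$. The area under the resonance obeys the same bound as the width of the zone, and its height tends to zero for runs of $o(L^3)$ sweeps. These results prove, with rates, the disappearance of the zone and of the resonance that [1] inferred from three lattice sizes. They also show that the different lobe patterns of $M_x$ and $M_y$ are two projections of one distribution.

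The estimates are asymptotic and give no numerical information for $L\le30$. The exponent $1/40$ is far from the value $3$ expected at a first-order transition, and most of the loss occurs in Proposition 3. We have not analysed the laminar-length exponents of [1]. The order of the transition remains open, and every theorem above holds for either order.
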